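# BET against the Oracle: The Exponent 3/2 in Testing Independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how many more observations a single test of independence needs than a test built for the true alternative. Let $n^*(C)$ be the smallest sample size at which some test, told the copula $C$ but not the marginal distributions, separates $C$ from independence. We construct one rank test, the Block BET, that detects every bivariate copula with $n^*(C)^{3/2}$ observations, up to a logarithmic factor. The test runs in nearly linear time, and the copula may be rough or singular. We also show that no test improves the exponent $3/2$. The main step is an inverse theorem: whenever the ranks reveal a dependence, the copula has a large local discrepancy at one of a few explicit scales. Its proof bounds the second moment of the rank likelihood through the Hadamard transform, an inequality for signed permanents and a two-parameter martingale.

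## 1 Introduction

A test of independence has to be chosen before the form of the dependence is known. Its user therefore pays a price, in observations, relative to someone who knows what to look for. In this paper we determine that price for two continuous variables. We observe i.i.d. pairs $(X_i,Y_i)$ with continuous but unknown marginal distributions. Their copula $C$ is regarded as a probability measure on $[0,1]^2$, and independence means that $C$ is the uniform measure $P_0$.

Zhang (2019) showed that no test is uniformly consistent against the copulas at a fixed total variation distance from $P_0$, so that every test has blind spots. That paper introduced binary expansion testing (BET), which recovers uniformity by fixing a depth in the binary expansions of the two variables. The guarantees available for this and other methods fall into three classes.

(a) *Consistency and efficiency.* The rank tests of Hoeffding (1948), Bergsma and Dassios (2014) and Chatterjee (2021) eventually detect each fixed alternative. Efficiencies of pattern-based tests are studied by Baringhaus and Grübel (2026). These results do not compare sample sizes uniformly over alternatives.

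(b) *Minimax rates over a prescribed class.* Optimal rates are known for finite tables (Diakonikolas and Kane, 2016) and for smooth densities (Berrett et al., 2021; Albert et al., 2022; Kim et al., 2022). The optimality theorem for the Max BET of Zhang (2019) concerns a few dominant interactions at a given depth, with known marginals. Each result is silent outside its class.

(c) *Comparison with an oracle.* Zhang et al. (2021) use the Neyman–Pearson test for the true alternative as a benchmark and design a statistic to imitate it. For discrete two-sample problems, Acharya et al. (2011, 2012) introduced competitive testing. They match the best label-invariant test on $n$ observations with about $n^{3/2}$ observations and prove a lower bound of about $n^{7/6}$. Our formulation follows theirs. Their problem has no order structure, and their arguments do not apply to ranks.

We give a guarantee of type (c) that holds for every copula. Let $n^*(C)$ be the sample size needed by the best test that knows $C$ but not the marginals. Our results are as follows.

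1. A single rank test detects every $C$ with $n^*(C)^{3/2}$ observations, times a power of $\log n^*(C)$. See Theorem 4.1.
2. Every test needs at least a constant times $n^{3/2}$ observations for some $C$ with $n^*(C)\le n$. See Theorem 4.2. For the Max BET the exponent is at least $2$. See Proposition 4.4.
3. An explicit local discrepancy gives a lower bound on $n^*(C)$ for every copula. See Theorem 3.2 and Corollary 3.3.

We know of no earlier guarantee of this form for independence.

Section 2 defines the benchmark. Section 3 presents the inverse theorem. Section 4 introduces the Block BET and establishes its optimality. Section 5 treats computation, and Section 6 concludes. All proofs are in the supplementary materials at the end. The letters $c,c',c_0,\dots$ denote positive absolute constants unless stated otherwise, and $c$ may change from line to line.

## 2 Motivation: Which Blind Spots Can Be Avoided?

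Suppose first that the marginals are known. Take a fine checkerboard copula whose density is $0$ or $2$ on each cell. Someone who knows the pattern can detect it with four observations. Yet for any fixed sample size, every test is nearly powerless against some such pattern; see (S8) with $\delta=1$. No test can compete with this oracle.

The oracle's advantage, however, comes from locating each observation exactly on the copula scale. With unknown marginals nobody can do this. The following benchmark counts a blind spot against a test only if someone else could have seen the dependence.

**Definition 2.1.** The *oracle sample size* $n^*(C)$ is the least $n$ for which some test on $n$ observations has both of these properties:

- it rejects with probability at most $1/10$ under every product distribution with continuous marginals;
- it rejects with probability at least $9/10$ under every distribution with continuous marginals and copula $C$.

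The test may depend on $C$ in any way and need not be based on ranks. Let $\pi$ be the permutation that sends the $X$-rank of each observation to its $Y$-rank. A *rank test* is a function of $\pi$ with values in $[0,1]$, read as a rejection probability. Under independence $\pi$ is uniform.

**Proposition 2.2.** *The minimum in Definition 2.1 is attained by a rank test.*

The proof is the Ramsey reduction to order-based procedures, as in Moran et al. (1985) and Diakonikolas et al. (2024). The problem is thus to understand when a permutation sampled from $C$ can be told from a uniform one.

## 3 The Basic Theory of Local Discrepancy

### 3.1 The Resolution of Ranks

We begin with the intuition behind the scales. Among $n$ uniform observations, knowing one order statistic determines the one $s$ ranks later to within about $\sqrt s/n$. A pattern of resolution $1/k$ therefore stays in phase with the ranks for about $(n/k)^2$ ranks, that is, over a distance $n/k^2$. Signal can accumulate within such a distance, while phases at larger distances are unrelated. This suggests measuring dependence on cells of width $1/k$, grouped into blocks of width $n/k^2$.

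Put $\mu=C-P_0$, extended by zero outside the unit square. For a rectangle $Q$ let
$$v(Q)=\sup\sum_{r,s}\mu(I_r\times J_s)^2 .$$
The supremum is over finite families of disjoint intervals $I_r$ in the horizontal side of $Q$ and disjoint intervals $J_s$ in its vertical side.

Let $n$ be a power of $4$, and let $k,l$ be powers of $2$ in $[\sqrt n,n]$. The *cells* at scale $(k,l)$ are those of the regular $k\times l$ grid. The *blocks* are those of the regular $(k^2/n)\times(l^2/n)$ grid. For a union $B$ of cells, write $v_{k,l}(B)=\sum_{Q\subset B}v(Q)$. A *strip* is a row or a column of the $n\times n$ grid.

**Definition 3.1.** The *local discrepancy* of $C$ at sample size $n$ is
$$\Delta_n(C)=\max\Bigg\{\max_{k,l}\ nkl\Big(\sum_{\text{blocks }B}v_{k,l}(B)^2\Big)^{1/2},\ \ \max_{\text{strips }S}\ n^3\,v_{n,n}(S)\Bigg\}.$$

### 3.2 An Inverse Theorem for Ranks

Write $E_C$ and $E_0$ for expectations under $C$ and $P_0$.

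**Theorem 3.2.** *There are absolute constants $\gamma$ and $n_0$ with the following property. If $n\ge n_0$ is a power of $4$ and $\Delta_n(C)\le(\log n)^{-\gamma}$, then every rank test $\psi$ on $n$ observations satisfies*
$$E_C\psi\le n^{\gamma}(E_0\psi)^{1/2}+2/n .$$

The factor $n^\gamma$ does no harm, because repeating a test reduces its errors exponentially.

**Corollary 3.3.** *If $n^*=n^*(C)<\infty$, then $\Delta_n(C)>(\log n)^{-\gamma}$ for some power of four $n$ with $n_0\le n\le c\,n^*\log(2n^*)$.*

The proof of Theorem 3.2 has three parts.

(a) *Separating neighboring ranks.* Order statistics in a short interval are dependent, and a singular copula can be sensitive to this. We write their joint density as an average of products of signed Walsh functions. Random signs make these functions uniformly flat, as in the randomized Hadamard transform of Ailon and Chazelle (2009).

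(b) *Summing over permutations.* The second moment of the rank likelihood becomes the expected permanent of a signed matrix. We bound it with the recursion of Heilmann and Lieb (1972). Related estimates for permanents appear in Roos (2015), Han and Niles-Weed (2024) and Li (2026).

(c) *Averaging over the unknown marginals.* What remains is a sum along independent random walks, which we split by time lag into two-parameter martingales. The idea that a random path averages out oscillations comes from Davie (2007).

## 4 The Block BET Procedure and Its Properties

### 4.1 The Procedure

Given $N$ observations, let $R=\lceil c_0\log N\rceil$ for a sufficiently large constant $c_0$. Let $m$ be the largest power of two with $25mR\le N$. If there is no such $m\ge2$, do not reject.

**Step 1.** Use $mR-1$ observations to cut each axis at every $R$-th order statistic. This gives $m$ intervals. Merge adjacent pairs repeatedly to obtain a partition into $2^a$ intervals at each level $0\le a\le\log_2m$. This is an empirical binary expansion.

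**Step 2.** A *batch* consists of a Poisson($m$) number of fresh observations and an independent Poisson($m$) number of mismatched pairs. A mismatched pair takes $X$ from one fresh observation and $Y$ from another. For a rectangle $Q$, let $D(Q)$ be the number of observations in $Q$ minus the number of mismatched pairs in $Q$. Draw four batches, giving $D_1,\dots,D_4$.

**Step 3.** Consider each choice of levels $a'\le a$ and $b'\le b$. Call the rectangles at levels $(a,b)$ *empirical cells* and those at levels $(a',b')$ *empirical blocks*. For each empirical block $B$, sum over its empirical cells to get
$$T_B=\sum_{Q\subset B}D_1(Q)D_2(Q),\qquad T_B'=\sum_{Q\subset B}D_3(Q)D_4(Q).$$
Put $T_\Sigma=\sum_BT_BT_B'$, $M=2^{a'+b'}$ and $\lambda=m^2/(2^{a+b}M)$.

**Step 4.** Perform Steps 2 and 3 a total of $R$ times and take the median of each statistic. Reject if, for some choice of levels, the median of some $T_B$ exceeds $128(1+\sqrt\lambda)$ or the median of $T_\Sigma$ exceeds $128(1+\lambda\sqrt M)$. If the observations run out, do not reject.

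We call this procedure the *Block BET*. It uses only comparisons within each coordinate and external randomness.

### 4.2 Power and Optimality of the Block BET

**Theorem 4.1.** *Under independence the Block BET rejects with probability at most $1/N$. For every copula $C$ with $n^*=n^*(C)<\infty$, it rejects with probability at least $1-1/N$ whenever*
$$N\ge c\,(n^*)^{3/2}\{\log(2n^*)\}^{\gamma+7}.$$

The test knows neither $C$ nor $n^*(C)$. The next theorem shows that the exponent cannot be reduced.

**Theorem 4.2.** *For every $\epsilon>0$ there is $c_\epsilon>0$ such that the following holds for all large $n$. Let $\varphi$ be any test on $N\le c_\epsilon n^{3/2}$ observations, even one that knows the marginals. Then some copula $C$ with $n^*(C)\le n$ satisfies $E_C\varphi\le E_0\varphi+\epsilon$.*

The hard copulas have density $1+O(n^{-1/2})$ and resolution about $n^{-1/2}$. At this resolution the oracle can still align the ranks with the whole pattern, while any other test faces about $n$ unknown signs.

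### 4.3 Interpretation of the Block BET

Theorem 4.1 gives a meaning to non-rejection that needs no model. Up to logarithmic factors, a dependence that the Block BET tends to miss with $N$ observations cannot be reliably detected by any test with $N^{2/3}$ observations.

As an example, take the bisection expanding cross $\mathrm{BEX}_d$ of Zhang (2019). It is the uniform distribution on the diagonals of the squares in a $2^{d-1}\times2^{d-1}$ grid. Its total variation distance from $P_0$ is one for every $d$, yet many tests fail on it as $d$ grows.

**Corollary 4.3.** *We have $n^*(\mathrm{BEX}_d)\ge c\,2^d/d^{\gamma+1}$. The Block BET detects $\mathrm{BEX}_d$ with probability at least $1-1/N$ whenever $N\ge c'd\,2^d$.*

With unknown marginals, the difficulty of this example is therefore shared by all tests, and the Block BET is optimal for it up to a power of $d$.

### 4.4 Relations to Other Binning Methods

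By Parseval's identity, $T_B$ is an average, over the binary interactions inside $B$, of products of symmetry statistics from two batches. The Max BET instead tests each global cross interaction separately, with a Bonferroni correction. This costs a polynomial factor.

**Proposition 4.4.** *Fix $0<\alpha<1/2$. For all large $n$ there is a copula with $n^*(C)\le n$ against which the level $\alpha$ Max BET with known marginals, at any depths, has power at most $2\alpha$ whenever $N\le cn^2/\log^2n$.*

Scanning over dyadic windows is also the basis of the test of Ma and Mao (2019). The statistic $T_B$ is a variant of the $\ell_2$ statistic of Chan et al. (2014). Dyadic covers built from sample coordinates are used by Diakonikolas et al. (2024). The additional statistic $T_\Sigma$ has degree four. It handles dependence that is spread over too many blocks for a scan and too few for a global sum.

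## 5 Connection to Computing

After Step 1, each point is stored as two strings of $\log_2m$ bits. Its cell and block at any level are prefixes of these strings. There are $O(\log^4N)$ choices of levels, and only occupied cells contribute to the statistics. The running time is therefore $N$ times a power of $\log N$.

## 6 Summary and Discussions

For two continuous variables with unknown marginals, the price of not knowing the alternative is the exponent $3/2$. One rank test attains it for all copulas, and no test does better.

Two questions remain open. We do not know whether a logarithmic factor is needed, and we have not tried to optimize it or the constants of the procedure. We also do not know the exponent for more than two variables or for random vectors.

## Supplementary Materials: Proofs

### S1 Proof of Proposition 2.2

Let $\varphi$ satisfy Definition 2.1. Fix $\epsilon\in(0,1)$ and an integer $M\ge n$. For integers $z_1<\dots<z_{2n}$ and permutations $\sigma,\tau$ of $\{1,\dots,n\}$, average $\varphi$ over the cube
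$$X_r\in[z_{\sigma(r)},z_{\sigma(r)}+1],\qquad Y_r\in[z_{n+\tau(r)},z_{n+\tau(r)}+1],\qquad r\le n,$$
and round down to a multiple of $\epsilon$. The resulting table, indexed by $(\sigma,\tau)$, gives a finite coloring of the $2n$-sets of integers. By Ramsey's theorem there are $2M$ integers on which the color is a constant table $\psi$.

For each of these integers $z$, choose independently and uniformly an interval of length $\epsilon$ inside $[z,z+1]$. Let the marginal of $X$ be uniform on the union of the lower $M$ intervals, and that of $Y$ uniform on the union of the upper $M$.

Under any copula, the observations fall in distinct intervals in both coordinates, except with probability at most $n^2/M$. In that case, given the copula sample, the $2n$ coordinates are independent, and each is uniform on a part of length $1-\epsilon$ of its unit interval. So the rejection probability of $\varphi$, averaged over the marginals, is within $n^2/M+(2n+1)\epsilon$ of that of $\psi$ applied to the ranks.

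Let $M\to\infty$ and $\epsilon\to0$ along a sequence on which $\psi$ converges. Averaging the limit over the labels of the observations gives the required function of $\pi$. ∎

### S2 Four Lemmas

In S2 and S3, $n$ is a large power of $4$ and $L=\lceil\log^2n\rceil$. Thus $e^{-L}$ is smaller than every power of $n$. We write $x\lesssim y$ if $x\le(\log n)^cy$, where $c$ does not depend on $\gamma$. We also write
$$\langle f,g\rangle=\int f(u)g(u')\,d\mu(u,u').$$

A *bin* is an interval $[a/n,(a+1)/n)$ with $a\in\mathbb Z$. Divide each bin into $n^2$ equal *atoms*, labeled in order by strings $x$ of $h=2\log_2n$ bits. Let $x|r$ denote the first $r$ bits of $x$.

A *sign system* $\varepsilon$ assigns a sign to every string of length at most $h$. An *$\varepsilon$-function* has the form
$$x\mapsto\varepsilon(x|r)\,w(x|r)\,\chi(x),\qquad 0\le r\le h .$$
Here $w$ is one of the $2^r$ Walsh functions of $r$ bits, and $\chi$ is either $1$ or the indicator that bit $r+1$ has a given value. Orthogonality of the Hadamard matrix gives
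$$1\{x|r=x'|r\}=2^{-r}\sum_w\varepsilon(x|r)w(x|r)\,\varepsilon(x'|r)w(x'|r).$$
Splitting according to the first bit at which $x$ and $x'$ differ, we obtain the following fact.

(∗) Each of $1\{x<x'\}$ and $1\{x\le x'\}$ is a nonnegative combination, of total weight at most $h+1$, of products of an $\varepsilon$-function of $x$ and an $\varepsilon$-function of $x'$.

Give each axis two sign systems $\varepsilon,\varepsilon'$. A *feature* is a function of one of two kinds.

- The indicator of an interval made of atoms. Its *carrier* is that interval.
- A function $1_I\,f f'$ on one bin, where $I$ is an interval of atoms, $f$ is an $\varepsilon$-function or $1$, and $f'$ is an $\varepsilon'$-function or $1$. Its carrier is the bin.

**Lemma S1.** *The four sign systems can be chosen so that $|\langle\phi,\phi'\rangle|\lesssim v(I\times J)^{1/2}$ for all horizontal features $\phi$ and vertical features $\phi'$, where $I$ and $J$ are their carriers.*

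*Proof.* Choose all signs independently at random. Suppose $\phi$ involves signs, and let $r$ be the largest prefix length in its factors. On each subinterval with a given $r$-bit prefix $z$, the feature is a sign times the indicator of a nonrandom interval $I_z$. Given the other sign system, these signs are independent and uniform. Hence $\phi=\sum_z\zeta_z1_{I_z}$, with disjoint intervals and independent uniform signs. Otherwise $\phi$ is a single indicator. The same holds for $\phi'$.

Khintchine's inequality, applied twice with Minkowski's inequality, bounds the $p$-th moment norm of $\langle\phi,\phi'\rangle$ by $p\,v(I\times J)^{1/2}$ for $p\ge2$. Take $p=L$. By Markov's inequality, the bound $eL\,v(I\times J)^{1/2}$ fails with probability at most $e^{-L}$. Only polynomially many pairs need to be considered, since $\mu$ vanishes outside the unit square. A union bound completes the proof. ∎

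Fix such sign systems from now on.

**Lemma S2.** *Take $t\le L$ independent uniform points in a bin. Let $p(x_1,\dots,x_t)$ be the density, relative to the uniform law, of the atoms containing their order statistics. There are random functions $f_1,\dots,f_t$ on the bin such that*
$$p(x_1,\dots,x_t)=E\prod_if_i(x_i).$$
*Each $f_i$ has average one and is a combination of features carried by the bin, with total absolute coefficient $\lesssim1$.*

*Proof.* Identify atoms with integers, and let $\theta_i$ be independent and uniform on $[0,1]$. For $S\subset\{1,\dots,t\}$, the marginal density of $x_S$ is
$$p_S(x_S)=t!\,P(x_1+\theta_1<\dots<x_t+\theta_t),$$
where the $x_i$ with $i\notin S$ are also independent and uniform.

Condition on all the $\theta_i$ and on the $x_i$ with $i\notin S$. The points outside $S$ are in increasing order with probability $1/(t-|S|)!$. When they are, the event is described by an interval constraint on each $x_i$ with $i\in S$, and by a constraint $x_i<x_{i+1}$ or $x_i\le x_{i+1}$ whenever $i,i+1\in S$. Apply (∗), using $\varepsilon$ for odd $i$ and $\varepsilon'$ for even $i$. This gives
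$$p_S=\int\prod_{i\in S}\phi_i\,d\nu_S ,$$
where $\nu_S$ is a nonnegative measure on tuples of features, of mass at most $\{L(h+1)\}^{|S|}$.

Let $\phi^\circ$ be $\phi$ minus its average over the bin. The Hoeffding decomposition of $p$ is
$$p=1+\sum_{S\ne\emptyset}\int\prod_{i\in S}\phi_i^\circ\,d\nu_S .$$
Put $A=2L^2(h+1)$. The measures $A^{-|S|}\nu_S$, for $S\neq\emptyset$, have total mass at most $(1+1/(2L))^L-1<1$. Draw $(S,\phi)$ from them, taking $S=\emptyset$ with the remaining probability. Draw signs $\zeta_i$, $i\in S$, uniformly subject to having product one.

Set $f_i=1+A\zeta_i\phi_i^\circ$ for $i\in S$, and $f_i=1$ otherwise. For nonempty $S$, averaging $\prod f_i$ over the signs gives $1+A^{|S|}\prod_{i\in S}\phi_i^\circ$. The claim follows. ∎

Integrating out the other variables shows that $Ef_i$ is the density, on atoms, of the $i$-th order statistic.

**Lemma S3.** *Let $W$ be a real $n\times n$ matrix whose absolute row and column sums are at most $1/100$. Put $\Xi=\|W\mathbf 1\|^2+\|W^T\mathbf 1\|^2+\|W\|_F^2$. Then*
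$$|\mathrm{per}(\mathbf 1\mathbf 1^T+nW)|/n!\le c\exp(\mathbf 1^TW\mathbf 1+c\,\Xi).$$

*Proof.* For $0\le\tau\le10$, let $w$ be the symmetric weight matrix of the bipartite graph with edge weights $\tau W_{ij}$. Call its vertex set $V$. For $U\subset V$, let $Z_U$ be the sum, over matchings in $U$, of the product of their weights. Put $x_i^U=Z_{U-i}/Z_U$. Splitting according to the partner of $i$ gives
$$1/x_i^U=1+\sum_{j\in U}w_{ij}x_j^{U-i}.\tag{S1}$$
Since $\sum_j|w_{ij}|\le1/10$, induction on $|U|$ shows that $Z_U>0$ and $x_i^U\in[4/5,6/5]$.

Subtracting (S1) for $U$ and for $U-z$ gives
$$|x_i^U-x_i^{U-z}|\le2|w_{iz}|+2\sum_{j\in U-i-z}|w_{ij}|\,|x_j^{U-i}-x_j^{U-i-z}|.$$
By induction, the left side is at most $\Gamma_{iz}$, where $\Gamma=\sum_{r\ge1}(2|w|)^r$ and $|w|$ is taken entrywise. The entries of $\Gamma$ are at most $1/4$, and $\|\Gamma\|_F\le3\|w\|_F$.

Write $x_i=x_i^V$, $y=x-\mathbf 1$ and $e_i=\sum_jw_{ij}(x_j^{V-i}-x_j)$. Then $\|e\|_\infty\le1$ and $\|e\|_1\le3\|w\|_F^2$. By (S1),
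$$1/x_i-1=(w\mathbf 1+wy+e)_i .$$
The operator norm of $w$ is at most $1/10$, so $\|y\|^2\le c\tau^2\Xi$. With $Z(\tau)=Z_V$, we conclude that
$$\tau\frac{d}{d\tau}\log Z(\tau)=\frac12\sum_ix_i(wx+e)_i=\tau\mathbf 1^TW\mathbf 1+O(\tau^2\Xi).$$
Hence $0<Z(\tau)\le\exp(\tau\mathbf 1^TW\mathbf 1+c\,\Xi)$.

A matching with $r$ edges extends to $(n-r)!$ permutations. The normalized permanent therefore equals $EZ(n/G)$, where $G$ has the Gamma($n+1$) distribution.

On $G\ge n/10$ we have $(n/G-1)\mathbf 1^TW\mathbf 1\le\theta|G-n|$, where $\theta=10\|W\mathbf 1\|/\sqrt n\le1/10$. Moreover $Ee^{\theta|G-n|}\le ce^{cn\theta^2}\le ce^{c'\Xi}$.

On $G<n/10$ we use $|Z(n/G)|\le(1+n/(100G))^n$. This part contributes at most $(0.11n)^n/n!\le e^{-n}\le\exp(\mathbf 1^TW\mathbf 1)$. ∎

The last lemma adapts standard martingale arguments (Pinelis, 1994; Delyon, 2009).

**Lemma S4.** *(a) Let $\xi_q$ be martingale differences in a Hilbert space. Suppose $\|\xi_q\|\le\beta_q$, where $\beta_q$ is predictable and $\sum\beta_q^2\le\beta^2$ for a constant $\beta$. Then $E\exp\{\|\sum\xi_q\|^2/(3\beta^2)\}\le e$.*

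*(b) Let $(\mathcal F_p)$ and $(\mathcal G_q)$ be independent filtrations. Let the real variable $\xi_{pq}$ be $\mathcal F_p\vee\mathcal G_q$-measurable, with mean zero given $\mathcal F_{p-1}\vee\mathcal G_q$ and also given $\mathcal F_p\vee\mathcal G_{q-1}$. Suppose $|\xi_{pq}|\le\beta_{pq}$, where $\beta_{pq}$ is $\mathcal F_{p-1}\vee\mathcal G_{q-1}$-measurable and $\sum\beta_{pq}^2\le\beta^2$. Then $E\exp\{|\sum\xi_{pq}|/(5\beta)\}\le4$.*

*Proof.* (a) Let $S_q$ be the partial sums, and let $\theta_q=1/(\beta^2+2\sum_{r\le q}\beta_r^2)$. By Hoeffding's lemma,
$$E_{q-1}e^{\theta_q\|S_q\|^2}\le\exp\{(\theta_q+2\theta_q^2\beta_q^2)\|S_{q-1}\|^2+\theta_q\beta_q^2\}.$$
Since $\theta_q+2\theta_q^2\beta_q^2\le\theta_{q-1}$, the process $\exp(\theta_q\|S_q\|^2-\sum_{r\le q}\theta_r\beta_r^2)$ is a supermartingale. Now use $\theta_q\ge1/(3\beta^2)$ and $\sum\theta_r\beta_r^2\le1$.

(b) Put $\rho_p=\sum_q\xi_{pq}$ and
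$$V=\sum_p\big(\rho_p^2+E[\rho_p^2\mid\mathcal F_{p-1}\vee\mathcal G_\infty]\big).$$
The inequality $e^{x-x^2}\le1+x+x^2$ holds for all real $x$. Applied to successive $p$, it gives $E\exp(\theta\sum\rho_p-\theta^2V)\le1$. By Cauchy–Schwarz,
$$E\exp\Big(\frac\theta2\sum\rho_p\Big)\le(Ee^{\theta^2V})^{1/2}.$$
Condition on $\mathcal F_\infty$. Regard $\rho_p$ both as a number and as an element of $L^2$ of the conditional law of step $p$ given $\mathcal F_{p-1}$. Then $V$ is the squared norm of a Hilbert-valued $\mathcal G$-martingale. Its $q$-th increment has squared norm at most $2\sum_p\beta_{pq}^2$. Apply (a) with $\theta=\pm1/(\sqrt6\beta)$. ∎

### S3 Proofs of Theorem 3.2 and Corollary 3.3

Write $\Delta=\Delta_n(C)$. The constant $\gamma$ is chosen last.

**Step 1: the second moment is a permanent.** Let $\bar C$ spread the mass of $C$ uniformly within each product of two atoms, and let $\varrho$ be its density. Samples from $C$ and $\bar C$ can be coupled to lie in the same atoms. Their permutations then agree unless two points share an atom in some coordinate, which has probability at most $1/n$.

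Let $a_i$ and $b_j$ index the bins of the order statistics $U_{(i)}$ and $V_{(j)}$ of the copula sample. Let $\Omega$ be the event that, on both axes, no bin has more than $L$ points and no $L$ consecutive bins in $[0,1]$ are empty. The marginals are uniform, so $P(\Omega^c)\le1/n$.

Under $P_0$, the two sets of order statistics and $\pi$ are independent. Under $\bar C$, the law of $\pi$ restricted to $\Omega$ therefore has density
$$\mathcal L(\pi)=E_0\Big[1_\Omega\prod_i\varrho(U_{(i)},V_{(\pi(i))})\Big]$$
relative to the uniform law. By Cauchy–Schwarz,
$$E_C\psi\le(E_0\mathcal L^2)^{1/2}(E_0\psi)^{1/2}+2/n .$$
It suffices to bound $E_0\mathcal L^2$ by a fixed power of $n$.

Given the bins, apply Lemma S2 independently in each bin, and multiply the functions by $n$. This attaches signed densities $f_i$ and $g_j$, of integral one, to the horizontal and vertical ranks. With $H_{ij}=\langle f_i,g_j\rangle$,
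$$\mathcal L(\pi)=E\Big[1_\Omega\prod_i(1+H_{i\pi(i)})\Big].$$
Let primes denote an independent copy, and let $\circ$ be the entrywise product. Then
$$E_0\mathcal L^2=E\big[1_\Omega1_{\Omega'}\,\mathrm{per}(\mathbf 1\mathbf 1^T+nW)/n!\big],\qquad W=(H+H'+H\circ H')/n .$$

**Step 2: removing the permanent.** Let $Q_{ab}$ be the product of bins $a$ and $b$. Lemma S1 gives $H_{ij}^2\lesssim n^4v(Q_{a_ib_j})$. On $\Omega$, Definition 3.1 then yields
$$\max_i\frac1n\sum_jH_{ij}^2\lesssim\Delta,\qquad\max_j\frac1n\sum_iH_{ij}^2\lesssim\Delta,\qquad\frac1{n^2}\sum_{i,j}H_{ij}^4\lesssim\Delta^2 .$$
The first two bounds use the strips, and the third uses the scale $(n,n)$. So the absolute row and column sums of $W$ are $\lesssim\sqrt\Delta$, and $\|W\|_F^2\lesssim\Delta$. For large $\gamma$, Lemma S3 applies and $\|W\|_F\le1$.

By Hölder's inequality and symmetry, it remains to bound
$$E\big[1_\Omega1_{\Omega'}\exp(c_1|\mathbf 1^TK\mathbf 1|)\big]\quad\text{and}\quad E\big[1_\Omega1_{\Omega'}\exp(c_1\|K\mathbf 1\|^2)\big]\tag{S2}$$
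by a fixed power of $n$, for $K=H/n$ and for $K=H\circ H'/n$. Here $c_1$ is an absolute constant.

In each case we pass to a reference law, at the cost of a fixed power of $n$. Under that law we write $\mathbf 1^TK\mathbf 1$ and $K\mathbf 1$ as sums of $\lesssim1$ terms. Each term is either bounded by $\beta$ or covered by Lemma S4, with $\beta\lesssim\sqrt\Delta+1/n$. For large $\gamma$, convexity then bounds the exponential moments under the reference law by a constant.

**Step 3: the matrix $K=H/n$.** As reference law, give the bins in $[0,1]$ on both axes independent Poisson(1) counts, conditioned to be at most $L$. A Poisson($n$) variable equals $n$ with probability at least $1/(3\sqrt n)$. So the true law restricted to $\Omega$ is at most $9n$ times the reference law.

Let $F_a$ be the sum of the $f_i$ in bin $a$, and let $G_b$ be the sum of the $g_j$ in bin $b$. These are independent. The functions $\sum_aEF_a$ and $\sum_bEG_b$ are constant on $[0,1]$, and $\mu$ has zero marginals. Therefore
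$$\mathbf 1^TK\mathbf 1=\frac1n\sum_{a,b}\langle F_a-EF_a,G_b-EG_b\rangle,\qquad(K\mathbf 1)_i=\frac1n\sum_b\langle f_i,G_b-EG_b\rangle .$$
After division by $n$, each term is $\lesssim n\,v(Q_{ab})^{1/2}$ in absolute value, with $a=a_i$ in the second sum. The strip bound gives $n^2\sum_{a,b}v(Q_{ab})\le\Delta$. Lemma S4(b) applies to the first sum. Lemma S4(a) applies to the second, given the horizontal data. In both cases $\beta\lesssim\sqrt\Delta$.

**Step 4: a reference law for $K=H\circ H'/n$.** A *cycle* is a run of empty bins followed by one occupied bin. Give it the law that arises from independent Poisson(1) counts, conditioned on the run being shorter than $L$ and the count being at most $L$. Lay independent cycles on the line starting at $-1$, attach the functions of Lemma S2, and number the points $1-n,2-n,\dots$. Only the points $1,\dots,n$ enter $K$. Use four independent processes of this kind, one for each axis of each copy.

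With probability at least $1/(6\sqrt n)$, a cycle ends exactly at $0$ with exactly $n$ points placed. The following cycles then reproduce any configuration allowed by $\Omega$ with at least $1/(3\sqrt n)$ times its true probability. So the true law restricted to $\Omega\cap\Omega'$ is at most $(18n)^4$ times the reference law.

Set $a_{-n}=-n-1$. Under the reference law we always have
$$0\le a_{i+1}-a_i\le L,\qquad\text{and each value of }a_i\text{ occurs at most }L\text{ times}.\tag{S3}$$
Let $\mathcal F_i$ be generated by the cycles of the two horizontal processes, up to and including those that contain point $i$. Take $\mathcal F_{-n}$ to be trivial. Define $\mathcal G_j$ likewise for the vertical processes.

For $s\in\{1,4,16,\dots,n\}$, put $k=n/\sqrt s$ and $f_i^{(s)}=E[f_i\mid\mathcal F_{i-s+1}]$. We claim the following.

(∗∗) Up to a uniform error $n^{-20}$, the function $f_i^{(s)}$ is a combination of features with total absolute coefficient $\lesssim k$. Their carriers lie within distance $\lesssim1/k$ of $(a_{i-s+1}+s)/n$.

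For $s\le4L$ this follows from Lemma S2 and (S3).

For $s>4L$, point $i$ is the $s'$-th point after bin $a_{i-s+1}$, where $s'\in[s-L,s]$ is $\mathcal F_{i-s+1}$-measurable. If the cycles were not conditioned, $f_i^{(s)}$ would be the Gamma density with shape $s'$ and rate $n$, started at the end of that bin and averaged over atoms. The conditioning changes it by $O(n^4e^{-L})$. This density is unimodal, has height $O(k)$, and is smaller than every power of $n$ at distances beyond $L/k$ from its mean. A nonnegative unimodal step function is a combination of interval indicators whose total weight is its height. This proves (∗∗).

**Step 5: bounds on blocks.** Define $g_j^{(t)}$ in the same way, put $l=n/\sqrt t$, and let $H_{ij}^{(s,t)}=\langle f_i^{(s)},g_j^{(t)}\rangle$. If a rectangle meets $\lesssim1$ cells, Cauchy–Schwarz shows that its value of $v$ is $\lesssim$ the sum of their values. So Lemma S1 and (∗∗) give
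$$|H_{ij}^{(s,t)}|^2\lesssim k^2l^2\sum_Qv(Q)+n^{-30}.\tag{S4}$$
The sum is over the cells at scale $(k,l)$ that lie within distances $\lesssim1/k$ and $\lesssim1/l$ of the two locations in (∗∗). By (S3), each cell occurs for $\lesssim(n/k)(n/l)$ pairs $(i,j)$. The same statements hold, with the same grid, when $s$ is replaced by $4s\le n$ or $t$ by $4t\le n$.

The four processes are independent, so
$$K_{ij}^{(s,t)}:=E[K_{ij}\mid\mathcal F_{i-s+1}\vee\mathcal G_{j-t+1}]=H_{ij}^{(s,t)}H_{ij}'^{(s,t)}/n .$$
Set $K^{(s,t)}=0$ if $s=4n$ or $t=4n$.

For $s<n$, divide $\{1,\dots,n\}$ into the sets $I_p=(4s(p-1),4sp]$, and put $z_p=4s(p-2)$. For $s=n$, use the single set $I_1=(0,n]$ and $z_1=-n$. Define $J_q$ and $w_q$ from $t$ in the same way.

By (S3), all locations involved for $i\in I_p$ lie within $\lesssim s/n$ of $a_{z_p}/n$. The length $s/n=n/k^2$ is exactly the width of a block. Let $\mathcal B_{pq}$ be the set of blocks within distances $\lesssim s/n$ and $\lesssim t/n$ of $(a_{z_p}/n,b_{w_q}/n)$ or of $(a'_{z_p}/n,b'_{w_q}/n)$. Summing (S4) and using $|xy|\le x^2+y^2$, we obtain
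$$\sum_{i\in I_p,\,j\in J_q}|K_{ij}^{(\tilde s,\tilde t)}|\le\beta_{pq}:=(\log n)^c\Big\{nkl\sum_{B\in\mathcal B_{pq}}v_{k,l}(B)+n^{-20}\Big\}$$
for $\tilde s\in\{s,4s\}$ and $\tilde t\in\{t,4t\}$.

The bound $\beta_{pq}$ is $\mathcal F_{z_p}\vee\mathcal G_{w_q}$-measurable. Each $\mathcal B_{pq}$ contains $\lesssim1$ blocks. By (S3), each block belongs to $\lesssim1$ of these sets. Hence, on every realization,
$$\sum_{p,q}\beta_{pq}^2\lesssim(nkl)^2\sum_Bv_{k,l}(B)^2+n^{-30}\le\Delta^2+n^{-30}.\tag{S5}$$

**Step 6: the martingales.** By telescoping,
$$K=\sum_{s,t}\big(K^{(s,t)}-K^{(4s,t)}-K^{(s,4t)}+K^{(4s,4t)}\big).$$
Fix $(s,t)$, and let $\xi_{pq}$ be the sum of the entries of this term over $I_p\times J_q$. Then $|\xi_{pq}|\le4\beta_{pq}$.

If $s<n$, then $\xi_{pq}$ is $\mathcal F_{z_{p+2}}\vee\mathcal G_\infty$-measurable. It has mean zero given $\mathcal F_{z_p}\vee\mathcal G_\infty$, because $i-4s+1>z_p$ for $i\in I_p$. The analogous statements hold in $q$ if $t<n$.

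Now fix the parities of $p$ and $q$. If $s,t<n$, Lemma S4(b) applies. If exactly one of $s,t$ equals $n$, Lemma S4(a) applies, given the processes on that axis. If $s=t=n$, there is one bounded term. By (S5), $\beta\lesssim\Delta+1/n$ in every case. This handles $\mathbf 1^TK\mathbf 1$.

For $K\mathbf 1$, write $K=\sum_t(K^{(1,t)}-K^{(1,4t)})$ and condition on $\mathcal F_\infty$. Fix $t$. Summing the columns in $J_q$ of the corresponding term gives a vector of squared norm at most $4\sum_p\beta_{pq}^2$, where $\beta_{pq}$ is taken with $s=1$. For $t<n$ and each parity of $q$, these vectors are martingale differences, and Lemma S4(a) applies. For $t=n$ there is one bounded vector.

This bounds (S2) and proves Theorem 3.2. ∎

*Proof of Corollary 3.3.* Let $n$ be the least power of $4$ above $c_2n^*\log(2n^*)$. Split $n$ observations at random into $j=\lfloor n/n^*\rfloor$ groups of size $n^*$, discarding the rest. Apply the rank test of Proposition 2.2 to each group, and take a majority vote. Both error probabilities are at most $e^{-0.32j}$. For large $c_2$ we have $n\ge n_0$ and $e^{-0.32j}\le n^{-2\gamma-2}$. The conclusion of Theorem 3.2 fails for this test, so its hypothesis must fail. ∎

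### S4 Proof of Theorem 4.1

We work on the copula scale. Call the partition of Step 1 *regular* if all its finest intervals have length in $[1/(2m),2/m]$. Each length is Beta($R,(m-1)R$). By Chernoff bounds, the partition is regular and the observations do not run out, except with probability $O(me^{-cR})$. We may therefore fix a regular partition and assume an unlimited supply of observations. The level $a$ intervals then have length within a factor $2$ of $2^{-a}$.

**Moments.** Fix a choice of levels. The $D(Q)$ are independent over empirical cells. They have mean $\delta_Q=m\mu(Q)$ and variance $\sigma_Q^2=\delta_Q+2\nu_Q$, where $\nu_Q=mP_0(Q)$. Regularity gives $\sum_{Q\subset B}\nu_Q^2\le16\lambda$.

Put $e_B=\sum_{Q\subset B}\delta_Q^2$ and $e_\Sigma=\sum_Be_B^2$. Then $ET_B=e_B$ and $ET_\Sigma=e_\Sigma$. The variances are
$$V_B=\operatorname{Var}T_B=\sum_{Q\subset B}(\sigma_Q^4+2\sigma_Q^2\delta_Q^2)\le c\{\lambda+e_B(1+\sqrt\lambda+\sqrt{e_B})\},$$
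$$\operatorname{Var}T_\Sigma=\sum_B(V_B^2+2V_Be_B^2)\le c\{M\lambda^2+\lambda e_\Sigma+u^2e_\Sigma+ue_\Sigma^{3/2}\},$$
where $u=1+\sqrt\lambda+e_\Sigma^{1/4}$.

**Level.** Under independence the means vanish, $V_B\le64\lambda$ and $\operatorname{Var}T_\Sigma\le M(64\lambda)^2$. By Chebyshev's inequality, each statistic exceeds its threshold with probability at most $1/4$. Its median does so with probability at most $e^{-R/8}$. There are at most $N^3$ statistics, so the level is at most $1/N$ when $c_0$ is large.

**Power.** Let $\kappa$ be a large absolute constant, and consider the inequalities
$$\max_Be_B\le\kappa(1+\sqrt\lambda),\qquad e_\Sigma\le\kappa(1+\lambda\sqrt M).\tag{S6}$$
Suppose one of them fails for some choice of levels. By the variance bounds, the corresponding statistic has variance at most $c\kappa^{-1/4}$ times its squared mean. Its mean is more than twice its threshold. So its median exceeds the threshold with probability at least $1-e^{-R/8}$.

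It remains to show that, if (S6) holds for all choices of levels and $m\ge n^{3/2}$, then
$$\Delta_n(C)\le c(\log m)^4\,n^{3/2}/m .\tag{S7}$$
Indeed, take $n$ from Corollary 3.3. We have $m\ge cN/\log N$, so under the condition of Theorem 4.1, (S7) contradicts that corollary. Thus (S6) fails for every regular partition, and the power is at least $1-1/N$.

**Proof of (S7).** Let $Q$ be a cell of the regular $k\times l$ grid. Any interval in its horizontal side is a disjoint union of empirical intervals, at most two from each level, and at most two fragments of finest empirical intervals. All levels used satisfy $2^a\ge k/2$. The same holds vertically.

Each rectangle $I_r\times J_s$ in the definition of $v(Q)$ thus splits into $O(\log^2m)$ pieces, and all these pieces are disjoint. A piece without a fragment is an empirical cell. A piece with a fragment lies in an empirical cell $Q'$ with $2^a=m$ or $2^b=m$. The pieces inside such a $Q'$ satisfy
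$$\sum\mu(\text{piece})^2\le(C+P_0)(Q')^2\le2\mu(Q')^2+8P_0(Q')^2 .$$
By Cauchy–Schwarz,
$$v(Q)\le c\log^2m\sum_{2^a\ge k/2,\ 2^b\ge l/2}\ \sum_{Q'\text{ meets }Q}\big\{\mu(Q')^2+1\{\max(2^a,2^b)=m\}\,P_0(Q')^2\big\}.$$
Each $Q'$ meets $O(1)$ cells of the regular grid. By the triangle inequality, it suffices to show that each of the $O(\log^2m)$ pairs $(a,b)$ contributes $O(n^{3/2}/m)$ to $\Delta_n$.

For the block term, choose $2^{a'}=\min(2^a,k^2/n)$ and $2^{b'}=\min(2^b,l^2/n)$. Every block meets $O(1)$ empirical blocks, and conversely. Also $M$ is within a constant factor of $(kl/n)^2$, so $\lambda\sqrt M\le cm^2n/(kl)^2$. By (S6), the terms $\mu(Q')^2$ contribute at most
$$c\,nkl\,\frac{\sqrt{e_\Sigma}}{m^2}\le c\Big(\frac{n^3}{m^2}+\frac{n^{3/2}}m\Big).$$
The terms $P_0(Q')^2$ sum to at most $c/\{Mm\min(k,l)\}$ in each block. They contribute at most
$$\frac{c\,nkl}{\sqrt M\,m\min(k,l)}\le\frac{c\,n^{3/2}}m .$$

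For a vertical strip, choose $2^{a'}=\min(2^a,n)$ and $b'=0$. Then $\lambda\le8m^2/n^3$, and the strip meets $O(1)$ empirical blocks. The terms $\mu(Q')^2$ contribute at most
$$c\,n^3\max_B\frac{e_B}{m^2}\le c\Big(\frac{n^3}{m^2}+\frac{n^{3/2}}m\Big).$$
The terms $P_0(Q')^2$ contribute at most $cn/m$. Horizontal strips are treated symmetrically. This proves (S7) and the theorem. ∎

### S5 Proofs of Theorem 4.2 and Proposition 4.4

Let $k=2^d$, and assign a sign $\sigma$ to each of the $k^2/4$ dyadic squares of depth $d-1$. Let $g=\sigma\dot A_d\dot B_d$, where $\dot A_d$ and $\dot B_d$ are the $d$-th binary digits of the two coordinates, coded as $\pm1$. For $0<\delta\le1$, the density $1+\delta g$ defines a copula $C_\sigma$.

We use the random-sign argument of Ingster (1993) and Paninski (2008). Mix the laws of $N$ observations over uniform $\sigma$. The second moment of the likelihood ratio is
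$$E_{\sigma,\sigma'}\Big(1+\frac{4\delta^2}{k^2}\sum\sigma\sigma'\Big)^N\le\exp(2N^2\delta^4/k^2).\tag{S8}$$

Take $\eta\sqrt n/2<k\le\eta\sqrt n$, where $\eta$ is a small absolute constant. Put $n'=k\lfloor n/k\rfloor\ge n/2$ and $\delta=10/\sqrt{n'}$. If $N\le c_\epsilon n^{3/2}$ with $c_\epsilon$ small, then (S8) is at most $1+\epsilon^2$. The mixture is then within total variation distance $\epsilon$ of the null. To prove Theorem 4.2, it remains to show that $n^*(C_\sigma)\le n'$ for every $\sigma$.

With $n'$ observations, put
$$S=\sum_ig(U_i,V_i),\qquad\hat S=\sum_ig\Big(\frac{i-1/2}{n'},\frac{\pi(i)-1/2}{n'}\Big).$$
The variance of $S$ is at most $n'$. Its mean is $0$ under $P_0$ and $10\sqrt{n'}$ under $C_\sigma$.

Under $P_0$, condition on the order statistics. Then $\hat S-S=\sum_i\omega_{i\pi(i)}$ for a fixed array with $|\omega_{ij}|\le2$. An entry vanishes unless rank $i$ or rank $j$ is placed in the wrong interval of length $1/k$. On each axis, the number of misplaced ranks is at most the sum of the deviations of the counts at the $k-1$ cut points. Its expectation is therefore at most $k\sqrt{n'}$.

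The conditional variance of $\hat S-S$ is at most $\sum\omega_{ij}^2/(n'-1)$, which has expectation at most $16k\sqrt{n'}$. The conditional mean is $-\sum_{i,j}g(U_i,V_j)/n'$, because $k$ divides $n'$. Its second moment is one. Hence, for large $n$,
$$P_0(|\hat S-S|>\sqrt{n'})\le25\eta .$$
By Cauchy–Schwarz, the same event has probability at most $\{25\eta(1+\delta^2)^{n'}\}^{1/2}\le5e^{50}\sqrt\eta$ under $C_\sigma$. Choose $\eta$ to make both bounds at most $1/40$. The rank test that rejects when $\hat S>5\sqrt{n'}$ then has both errors at most $1/16+1/40<1/10$. This proves Theorem 4.2. ∎

For Proposition 4.4, use the same family. By Hoeffding's inequality we can choose $\sigma$ so that every cross interaction has a mean $\theta$ with $\theta^2\le c\log n/n^2$.

The interactions with mean zero have their null distribution, and together they reject with probability at most $\alpha$. At most $k^2/4$ others exist. They are examined only when both depths are at least $d$, and then each is tested at level at most $\alpha_0=\alpha/(k-1)^2$.

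By Hölder's inequality with exponent $p=10\log n$, each of these rejects with probability at most $\alpha_0^{1-1/p}\exp(Np\theta^2/2)$. This is at most $3\alpha_0$ when $n$ is large and $N\le cn^2/\log^2n$. The total is at most $2\alpha$. ∎

### S6 Proof of Corollary 4.3

Put $w=2^{d-1}$, and call the $w^2$ squares of the construction *tiles*. On each tile, $\mu$ has zero marginals and total variation $2/w^2$. So $\mu(I\times J)$ receives contributions only from the at most four tiles that contain the corners of $I\times J$.

For $n\le w$, it follows that every cell at scale $(k,l)$ has
$$v(Q)\le4\cdot\frac{w^2}{kl}\cdot\frac4{w^4}.$$
Hence $\Delta_n\le16n^2/w^2$. The $n$ of Corollary 3.3 must therefore be at least $w/(4d^{\gamma/2})$, which gives the lower bound.

For the upper bound, the support consists of fewer than $4w$ line segments. Each charges at most $2m$ of the finest empirical cells, so $\sum_QC(Q)^2\ge1/(8wm)$. For a regular partition, $\sum_QP_0(Q)^2\le4/m^2$.

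Take $2^a=2^b=m$ and $a'=b'=0$. Then $\lambda=1$ and $\sqrt{e_B}\ge\sqrt{m/(8w)}-2$. So (S6) fails once $m\ge cw$, which holds for $N\ge c'd\,2^d$. ∎
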